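\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\R{\mathbb R}
\def\K{\mathbb K}
\def\SS{\mathbb S}
\def\cH{\mathcal H}
\def\cV{\mathcal V}
\def\cK{\mathcal K}
\def\cW{\mathcal W}
\def\pt{\partial}
\def\ep{\varepsilon}
\def\bn{\bar\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[A Willmore inequality in rank one symmetric spaces]{A Willmore inequality for hypersurfaces in complex, quaternionic and octonionic hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Willmore inequality in the complex, quaternionic and octonionic hyperbolic spaces by means of the weak inverse mean curvature flow. It implies that geodesic balls are the only isoperimetric regions in these spaces.
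\end{abstract}

\maketitle

\section{Introduction}

A closed convex hypersurface $\Sigma\subset\R^{n+1}$ with mean curvature $H$ satisfies the Willmore type inequality
\begin{equation}\label{eucl}
\int_\Sigma H^2\geq n^2\omega_n^{\frac2n}|\Sigma|^{\frac{n-2}n},
\end{equation}
where $\omega_n=|\SS^n|$. This follows from Minkowski's inequality, so by Guan and Li \cite{GL} it also holds when $\Sigma$ is star-shaped and mean convex. In real hyperbolic space, Li, Wei and Xiong \cite{LWX} found the sharp lower bound for $\int_\Sigma\sigma_2$ in terms of the area, for star-shaped two-convex $\Sigma$. Following \cite{BHW,LG}, they construct a monotone quantity along an inverse curvature flow and bound its limit by Beckner's Sobolev inequality \cite{Be} on the sphere at infinity. With this method Hu \cite{Hu} proved that
\begin{equation}\label{real}
\int_\Sigma H^2\geq n^2\Big(|\Sigma|+\omega_n^{\frac2n}|\Sigma|^{\frac{n-2}n}\Big)
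\end{equation}
for star-shaped mean convex hypersurfaces of real hyperbolic space. Willmore inequalities under a lower Ricci bound were obtained by Agostiniani, Fogagnolo and Mazzieri \cite{AFM} and by Jin and Yin \cite{JY}. All these results are modelled on umbilical hypersurfaces.

Here we consider the other rank one symmetric spaces of noncompact type, whose geodesic spheres are not umbilical. Let $M=\K H^m$, where $\K=\mathbb C,\mathbb H$ or $\mathbb O$, $m\geq2$, and $m=2$ if $\K=\mathbb O$. Put
\[
d=\dim_\R\K,\quad k=d-1,\quad q=d(m-1),\quad n=q+k,\quad N=q+2k .
\]
Then $\dim M=n+1$, and in polar coordinates $(r,\theta)\in\R^+\times\SS^n$ the metric is
\[
\bar g=dr^2+\sinh^2r\,g_{\cH}+\sinh^2r\cosh^2r\,g_{\cV}.
\]
Here $g_\cH+g_\cV$ is the round metric, split along the horizontal and vertical distributions of the Hopf fibration, of ranks $q$ and $k$. The geodesic sphere $S_r=\pt B_r$ has area and mean curvature
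\[
|S_r|=\omega_n\lambda(r),\quad \lambda(r)=\sinh^nr\cosh^kr,\qquad h(r)=n\coth r+k\tanh r .
\]
It is natural to ask whether geodesic spheres minimize $\int H^2$ for given area, as in \eqref{eucl} and \eqref{real}. To our knowledge this was open even for convex hypersurfaces in $\mathbb CH^2$. Pipoli \cite{P1,P2} studied the inverse mean curvature flow of star-shaped Hopf-invariant hypersurfaces in $\mathbb CH^m$ and $\mathbb HH^m$, and showed that the rescaled metrics tend to a conformal multiple of the sub-Riemannian metric $g_\cH$.

We answer the question with no symmetry or star-shapedness assumption. Write $P$ for the perimeter, and for a bounded set $\Omega$ let
\[
P^*(\Omega)=\inf\{P(F):\ F\supset\Omega,\ F\text{ bounded}\}.
\]
We call $\Omega$ {\it outward minimizing} if $P^*(\Omega)=P(\Omega)$. Convex domains have this property.

\begin{thm}\label{main}
Let $\Omega\subset M$ be a nonempty bounded open set with smooth boundary $\Sigma$, and define $r$ by $|S_r|=P^*(\Omega)$. Then
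\begin{equation}\label{maineq}
\int_\Sigma H^2\geq\int_{S_r}H^2=h(r)^2|S_r|,
\end{equation}
with equality only for geodesic balls. In particular, geodesic spheres are the unique minimizers of $\int H^2$ among outward minimizing boundaries of given area.
\end{thm}

We prove \eqref{maineq} with $H$ replaced by $H_+=\max(H,0)$. An argument in the spirit of Kleiner \cite{Kl} then gives the isoperimetric inequality.

\begin{thm}\label{iso}
If $F\subset M$ has finite perimeter and volume $|F|=|B_r|$, then $P(F)\geq|S_r|$. Equality holds only if $F$ is a geodesic ball up to a null set.
\end{thm}

This statement is known as the Gromov--Ros conjecture \cite{Gr,Ros}. Silini proved it for Hopf-symmetric sets \cite{S1} and for sets $C^1$-close to a ball \cite{S2}. To the best of our recollection, a proof by a second variation argument was announced by D.~Kalaj in 2026. We could not consult that work, so we claim no priority for Theorem \ref{iso}. Our main result is the stronger Theorem \ref{main}.

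The proof follows the plan of \cite{LWX}. We evolve $\Sigma$ by the weak inverse mean curvature flow of Huisken and Ilmanen \cite{HI}, define $r(t)$ by $|S_{r(t)}|=|\Sigma_t|$, and consider
\[
Q(t)=\frac1{|h'(r(t))|}\left(\frac1{|\Sigma_t|}\int_{\Sigma_t}H^2-h(r(t))^2\right).
\]
The usual inequality $|A|^2\geq H^2/n$ is not sharp on spheres of $M$. We replace it by an inequality that is sharp and holds up to a divergence (Proposition \ref{key}), and deduce that $Q(t)\leq Q(0)$. We then show that $Q$ cannot stay below a negative constant. In this step the sharp Folland--Stein inequality on $\SS^n$ takes the place of Beckner's inequality. Neither step needs any regularity of the flow hypersurfaces.

\section{Preliminaries}

Each tangent vector $v\neq0$ of $M$ lies in a unique $\K$-line $L_v$, of real dimension $d$. Let $\pi_v$ be the orthogonal projection onto $L_v$, and put $\Pi_v=|v|^2\pi_v$, $\Pi_0=0$. For $|v|=1$ the Jacobi operator of $v$ equals $-4$ on $\cV=L_v\cap v^\perp$ and $-1$ on $\cH=L_v^\perp$. In particular $\Ric=-(q+4k)\bar g$. The fibres of a Hopf fibration are equidistant \cite{GWZ}, so for unit $w$ the number $|\pi_vw|$ depends only on $L_v$ and $L_w$. Hence
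\begin{equation}\label{lines}
\tr(\Pi_v\Pi_w)=d\,|v|^2|\pi_vw|^2\qquad\text{for all }v\neq0\text{ and }w .
\end{equation}
Our convention is that $R(v,w,w,v)$ is the sectional curvature. Write $R=R_0-3T$, where $R_0$ is the algebraic curvature tensor of constant curvature $-1$. Then $T$ is parallel, and
\begin{equation}\label{T}
T(v,w):=T(v,w,w,v)=\tfrac1d\tr(\Pi_v\Pi_w)-\langle v,w\rangle^2 .
\end{equation}

The principal curvatures of $S_r$ are $a=\coth r+\tanh r$ on $\cV$ and $b=\coth r$ on $\cH$. Thus $ab-b^2=1$, $h=ka+qb>N$, and
\[
\psi:=-h'=ka^2+qb^2-(q+4k)>0 .
\]
Define $\cW$ by $\cW(|S_r|)=h(r)^2|S_r|$. Since $a\leq2b$ and $q\geq2$, we have $h^2\geq q^2b^2+2qkab\geq2qb^2+2ka^2$, so
\begin{equation}\label{Wprime}
\cW'(|S_r|)=h^2-2\psi>0 .
\end{equation}
We shall also use the functions
\[
\mu(r)=\frac{2\tanh^2r}{n-k\tanh^2r},\qquad c(r)=\frac{ka^2+qb^2-\mu kq}{h^2}.
\]
Note that $0<\mu<2/q\leq1$. A direct computation gives $2(1+k\mu)(a-b)=\mu h$. It follows that for all real $\alpha$ and $H$,
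\begin{equation}\label{quad}
(1+k\mu)\Big(\frac{\alpha^2}k+\frac{(H-\alpha)^2}q\Big)-\mu H\alpha\geq cH^2,
\end{equation}
with equality only for $\alpha=kaH/h$. Indeed, the left side is strictly convex in $\alpha$, and at this point its derivative vanishes and its value is $cH^2$.

The weak flow is approximated by graphs, so we work in $M\times\R$, with $T$ pulled back from $M$. Let $\Gamma\subset M\times\R$ be a hypersurface with unit normal
\[
\nu=s\nu_0-\tau\pt_z,\qquad \nu_0\in TM,\quad|\nu_0|=1,\quad s,\tau\geq0 .
\]
Let $A=\bn\nu$, $H=\tr A$, and let $e_i$ be an orthonormal basis of principal directions with curvatures $\kappa_i$. Then $T\Gamma=\cV\oplus\cH\oplus\R\eta$, where $\cV$ and $\cH$ belong to $\nu_0$, and $\eta=\tau\nu_0+s\pt_z$. Put
\[
\alpha=\tr_\cV A,\qquad\beta=\tr_\cH A,\qquad\gamma=\langle A\eta,\eta\rangle,
\]
so that $H=\alpha+\beta+\gamma$. We identify a hypersurface $\Sigma\subset M$ with the cylinder $\Sigma\times\R$, for which $\tau=\gamma=0$. Define a tangent vector field $Y$ and a function $\cK$ by
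\begin{align*}
\langle Y,e_i\rangle&=\sum_jT(e_i,e_j,\nu,Ae_j),\\
\cK&=\sum_i(H\kappa_i-\kappa_i^2)\,T(\nu,e_i)-\sum_{i,j}\kappa_i\kappa_j\,T(e_i,e_j).
\end{align*}
For $\K=\mathbb C$ and $\tau=0$, the identity in the next lemma amounts to Yano's formula \cite{Ya} for the field $J\nu$.

\begin{lem}\label{ident}
There is a constant $C=C(M)$ such that $|Y|\leq C|A|$ and
\begin{equation}\label{divY}
|\dv Y-\cK+kq|\leq C\tau .
\end{equation}
Moreover,
\begin{equation}\label{Kbound}
\cK\leq|A|^2+s^2H\alpha-\frac{s^2\alpha^2}k-(\alpha+\tau^2\gamma)^2-\frac dq\beta^2 .
\end{equation}
\end{lem}

\begin{proof}
The bound on $Y$ is clear. Since $T$ is parallel,
\[
\sum_i\nabla_i\,T_{ij\nu l}=-H\,T_{\nu j\nu l}-\sum_iA_{ij}T_{i\nu\nu l}+\sum_{i,p}A_{ip}T_{ijpl}.
\]
Contracting with $A_{jl}$ gives $\cK$. By the Codazzi equation $\nabla_iA_{jl}-\nabla_jA_{il}=R_{ij\nu l}$, we obtain
\[
\dv Y=\cK+\frac12\sum_{i,j,l}T_{ij\nu l}R_{ij\nu l}.
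\]
The last term is a smooth function of the unit vector $\nu$ and is invariant under isometries. The isometries are transitive on the unit vectors with $\tau=0$, so this term is a constant plus $O(\tau)$. To find the constant, take $\Gamma=S_r\times\R$. There $\dv Y$ is constant by symmetry and has integral zero over $S_r$, so it vanishes. On the other hand,
\[
\cK=ka(ka+qb)-ka^2-k(k-1)a^2-kqb^2=kq(ab-b^2)=kq .
\]
This proves \eqref{divY}.

By \eqref{lines} and \eqref{T}, $T(\nu,e_i)$ is $s^2$ times the squared length of the $\cV$-component of $e_i$. So the first sum in $\cK$ equals
\[
s^2(H\alpha-\tr_\cV A^2)\leq s^2(H\alpha-\alpha^2/k).
\]
Let $v_i$ be the projection of $e_i$ to $TM$, and put $S=\sum\kappa_i\Pi_{v_i}$ and $B=\sum\kappa_iv_i\otimes v_i$. Then $|B|\leq|A|$, and by \eqref{T}
\[
\sum_{i,j}\kappa_i\kappa_jT(e_i,e_j)=\tfrac1d|S|^2-|B|^2 .
\]
The projection of $\nu_0$ to $T\Gamma$ is $\tau\eta$. Hence \eqref{lines} gives
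\[
\tr(S\pi_{\nu_0})=d\tr(B\pi_{\nu_0})=d(\alpha+\tau^2\gamma).
\]
Since $\tr S=d\tr B$, we also have $\tr_\cH S=d\beta$. By the Cauchy--Schwarz inequality, $\frac1d|S|^2\geq(\alpha+\tau^2\gamma)^2+\frac dq\beta^2$, and \eqref{Kbound} follows.
\end{proof}

\begin{prop}\label{key}
Let $r>0$, and evaluate $a,b,h,\psi,\mu,c$ at $r$. Every hypersurface $\Sigma\subset M$ satisfies
\begin{equation}\label{keyeq}
|A|^2+\Ric(\nu,\nu)\geq\psi+c\,(H^2-h^2)+\mu\dv Y .
\end{equation}
Equality at a point forces $A=\frac Hh(a\id_\cV\oplus\, b\id_\cH)$ there. Furthermore,
\begin{equation}\label{cpsi}
\psi'=-2ch\psi .
\end{equation}
\end{prop}

\begin{proof}
We use \eqref{Kbound} with $\tau=\gamma=0$, then $|A|^2\geq\alpha^2/k+\beta^2/q$, and then \eqref{quad}:
\begin{align*}
|A|^2-\mu\cK&\geq(1-\mu)|A|^2+\mu d\Big(\frac{\alpha^2}k+\frac{\beta^2}q\Big)-\mu H\alpha\\
&\geq(1+k\mu)\Big(\frac{\alpha^2}k+\frac{\beta^2}q\Big)-\mu H\alpha\ \geq\ cH^2 .
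\end{align*}
Since $\cK=\dv Y+kq$ and $\psi-ch^2=\mu kq-(q+4k)$, this is \eqref{keyeq}. The equality statement follows because $\mu<1$. On $S_{r'}$, inequality \eqref{keyeq} reads
\[
\psi(r')\geq\psi(r)+c(r)\big(h(r')^2-h(r)^2\big).
\]
Equality holds at $r'=r$, and differentiating there gives \eqref{cpsi}.
\end{proof}

We now recall the facts about the flow that we need. They are Lemma 1.6, Theorem 2.2, Lemma 2.3, and Theorem 3.1 with Lemmas 3.4 and 3.5 of \cite{HI}, and they hold in all dimensions. We place the origin in $\Omega$. The subsolution required in \cite{HI} can be taken to be $r$ minus a constant, because $h>1$.

\begin{thm}[Huisken--Ilmanen \cite{HI}]\label{HI}
The weak inverse mean curvature flow of $\Omega$ exists. It is a proper, locally Lipschitz function $u\geq0$ on $M\setminus\Omega$ that vanishes on $\Sigma$. The sets $E_t=\Omega\cup\{u<t\}$, $t>0$, have the following properties.
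\begin{itemize}
\item[(i)] $P(E_t)=P_t:=P_0e^t$ for a constant $P_0>0$.
\item[(ii)] If $B_{r_1}\subset\Omega\subset B_{r_2}$, then $E_t$ lies between the concentric balls with perimeters $e^t|S_{r_1}|$ and $e^t|S_{r_2}|$.
\item[(iii)] There are $R_i\to\infty$ and $\ep_i\to0$, where $\ep_i$ may be taken arbitrarily small in terms of $R_i$, and smooth solutions of
\begin{equation}\label{reg}
\dv\frac{\bn u_i}{\sqrt{|\bn u_i|^2+\ep_i^2}}=\sqrt{|\bn u_i|^2+\ep_i^2}\qquad\text{on }\bar B_{R_i}\setminus\Omega
\end{equation}
that vanish on $\Sigma$ and are positive constants on $S_{R_i}$. They satisfy $u_i\geq\max(-\ep_i,r-C)$. On compact subsets of $M\setminus\Omega$ they are uniformly Lipschitz and converge uniformly to $u$.
\end{itemize}
\end{thm}

We may also assume that
\begin{equation}\label{barrier}
\langle\bn u_i,\nu_\Sigma\rangle\geq-\ep_i\qquad\text{on }\Sigma,
\end{equation}
where $\nu_\Sigma$ is the outer normal of $\Omega$. To see this, solve $\bar\Delta f=1$ on $B_{R_i}\setminus\bar\Omega$ with zero boundary values. Choose $\delta$ small in terms of $f$, and $\ep_i<\delta/4$. Then $\ep_i\delta f$ is a strict subsolution of \eqref{reg}, so it lies below $u_i$.

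\section{Monotonicity}

Let $\Sigma_t=\{u=t\}$, which has area $P_t$ for almost every $t>0$. Define $r(t)$ for $t\in\R$ by $|S_{r(t)}|=P_0e^t$, and regard $h,\psi,\mu,c$ as functions of $t$. The weak mean curvature of $\Sigma_t$ is $|\bn u|$, so we set
\[
Q(t)=\frac{\int_{\Sigma_t}|\bn u|^2-h^2P_t}{\psi P_t},\qquad
Q(0)=\frac{\int_\Sigma (H_\Sigma)_+^2-h^2P_0}{\psi P_0},
\]
where $H_\Sigma$ is the mean curvature of $\Sigma$. Since $r'(t)=1/h$, \eqref{cpsi} gives
\begin{equation}\label{ode}
\frac d{dt}(h^2P_t)=(h^2-2\psi)P_t,\qquad\frac d{dt}(\psi P_t)=(1-2c)\psi P_t .
\end{equation}
For a smooth flow,
\[
\frac d{dt}\int H^2=\int H^2-2\int\big(|A|^2+\Ric(\nu,\nu)+|\nabla\log H|^2\big),
\]
and $Q'\leq0$ follows from \eqref{keyeq} and \eqref{ode}. For the weak flow we carry out this computation on the graphs of $u_i/\ep_i$, as in \cite[\S5]{HI}. Monotonicity formulas for weak flows in all dimensions are also proved in \cite{BPP}, by another approximation.

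\begin{prop}\label{mono}
We have $Q(t)\leq Q(0)$ for almost every $t>0$.
\end{prop}

\begin{proof}
Write $\ep=\ep_i$. Let $\Gamma\subset M\times\R$ be the graph of $u_i/\ep$ with its downward normal $\nu$, and let $U=\ep z|_\Gamma$, which is $u_i$ viewed on $\Gamma$. By \eqref{reg},
\[
H=\sqrt{|\bn u_i|^2+\ep^2}=\frac\ep\tau,\qquad\nabla U=\ep s\eta,\qquad\Delta U=\ep^2 .
\]
We integrate with the measure $d\sigma=\ep\,d\mathrm{vol}_\Gamma=H\,d\mathrm{vol}_M$, and we put
\[
G=|A|^2+|\nabla\log H|^2 .
\]
All test functions of $U$ below vanish for large $U$. By Theorem \ref{HI}(iii), their supports lie over a fixed compact set, on which $H$ is uniformly bounded.

\smallskip
{\it Step 1.} We claim that for $r$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{step1}
G+\Ric(\nu,\nu)\geq\psi+c(H^2-h^2)+\mu\dv Y-C\tau(1+H^2).
\end{equation}
Differentiating $\tau=-\langle\nu,\pt_z\rangle$ gives
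\begin{equation}\label{gradH}
\nabla\log H=\frac s\tau A\eta,\qquad\text{and so}\qquad G\geq\frac{\alpha^2}k+\frac{\beta^2}q+\frac{\gamma^2}{\tau^2}.
\end{equation}
By \eqref{Kbound},
\[
G-\mu\cK\geq(1-\mu)G+\mu\Big(\frac{s^2\alpha^2}k+(\alpha+\tau^2\gamma)^2+\frac dq\beta^2-s^2H\alpha\Big).
\]
The right side is at least $(1-\mu)G-H\sqrt{kG}$. This is at least $cH^2$ when $G\geq\Lambda H^2$, for a large constant $\Lambda$.

If instead $G\leq\Lambda H^2$, then \eqref{gradH} gives $|\alpha|+|\beta|\leq CH$ and $|\gamma|\leq C\tau H$. We bound $G$ below by $\alpha^2/k+\beta^2/q$, and then replace $s^2$ by $1$, $\gamma$ by $0$ and $\beta$ by $H-\alpha$. The error is at most $C\tau H^2$, and the result is the left side of \eqref{quad}.

In both cases $G-\mu\cK\geq cH^2-C\tau H^2$. Now \eqref{step1} follows from \eqref{divY} and $\Ric(\nu,\nu)\geq-(q+4k)$.

\smallskip
{\it Step 2.} Since $\pt_z$ is parallel,
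\[
\Delta\tau+(|A|^2+\Ric(\nu,\nu))\tau=-\langle\nabla H,\nabla z\rangle .
\]
Substituting $\tau=\ep/H$, we find that the field $Z=\ep^{-2}H^2\nabla U-2\nabla\log H$ satisfies
\[
\dv Z=H^2-2\big(G+\Ric(\nu,\nu)\big),\qquad|\langle Z,\nabla U\rangle-H^2|\leq\ep^2+2\ep\sqrt G .
\]
Along $\Sigma$ write $\nu=s\nu_\Sigma-\tau\pt_z$, where now $s$ may be negative. The inner conormal of $\Gamma$ is $\eta=\tau\nu_\Sigma+s\pt_z$, and $\gamma=H-sH_\Sigma$. By the first formula in \eqref{gradH},
\[
\ep\langle Z,\eta\rangle=s\,(2sHH_\Sigma-H^2).
\]
Where $s\geq0$ this is at most $(H_\Sigma)_+^2$. Where $s<0$ we have $H\leq2\ep$ by \eqref{barrier}, so it is $O(\ep)$.

Let $\phi\geq0$ be smooth and vanish for large arguments. The divergence theorem for $\phi(U)Z$ gives
\begin{multline}\label{step2}
\int\Big(2\phi\,\big(G+\Ric(\nu,\nu)\big)-(\phi+\phi')H^2\Big)d\sigma\\
\leq\phi(0)\int_\Sigma(H_\Sigma)_+^2+C\ep+2\ep\int|\phi'|\sqrt G\,d\sigma .
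\end{multline}
Take $\phi$ to be the square of a cutoff function and absorb the last term. This shows that $\int_{\{U\leq t\}}G\,d\sigma$ is bounded independently of $i$, for each $t$. Hence the last term of \eqref{step2} tends to zero for every $\phi$.

\smallskip
{\it Step 3.} Let $f\geq0$ be smooth on $M\setminus\Omega$ with compact support. Testing \eqref{reg} with $f\cdot(u_i-u)$, which vanishes on $\Sigma$, gives
\[
\int_M\frac fH\langle\bn u_i,\bn u_i-\bn u\rangle\to0 .
\]
As $|\bn u_i|^2/H\geq H-\ep$, we get $\limsup\int_MfH\leq\int_Mf|\bn u|$. The opposite inequality for the lower limit holds by semicontinuity. So $H\,d\mathrm{vol}_M$ converges weakly to $|\bn u|\,d\mathrm{vol}_M$. By the coarea formula,
\begin{equation}\label{push}
\int g(U)\,d\sigma\to\int_0^\infty g(t)P_t\,dt
\end{equation}
for every continuous $g$ that vanishes for large $t$.

Given $0\leq\chi\in C_c^\infty((0,\infty))$, choose
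\[
\phi(t)=\frac1{\psi P_t}\int_t^\infty\chi\,\psi P_{t'}\,dt' .
\]
By \eqref{ode}, $(2c-1)\phi-\phi'=\chi$. Let $\zeta(t)\in[0,1]$ be smooth, with $\zeta=0$ for $t\leq\delta$ and $\zeta=1$ for $t\geq2\delta$. We multiply \eqref{step1}, taken at $r=r(U)$, by $\phi\zeta$, and we multiply $G+\Ric(\nu,\nu)\geq-C$ by $\phi(1-\zeta)$. There are three error terms. First, $\zeta(U)$ vanishes on $\Sigma$, so
\[
\Big|\int\phi\zeta\mu\dv Y\,d\sigma\Big|=\Big|\int(\phi\zeta\mu)'\langle Y,\nabla U\rangle\,d\sigma\Big|\leq C_\delta\,\ep\int_{\{\phi(U)\neq0\}}\sqrt G\,d\sigma\to0 .
\]
Second, $\tau\,d\sigma=\ep\,d\mathrm{vol}_M$, so the last term of \eqref{step1} contributes $O(\ep)$. Third, $\lim\int(1-\zeta)\,d\sigma\leq C\delta$ by \eqref{push}. We insert these estimates in \eqref{step2}, and let $i\to\infty$ and then $\delta\to0$. This gives
\[
\limsup_{i\to\infty}\int\chi(U)H^2d\sigma+\int_0^\infty2\phi\,(\psi-ch^2)P_t\,dt\leq\phi(0)\int_\Sigma(H_\Sigma)_+^2 .
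\]
By weak lower semicontinuity, the first term is at least
\[
\int_M\chi(u)|\bn u|^3=\int_0^\infty\chi(t)\int_{\Sigma_t}|\bn u|^2\,dt .
\]
By \eqref{ode} and integration by parts, the second term equals
\[
\phi(0)h(r(0))^2P_0-\int_0^\infty\chi h^2P_t\,dt .
\]
Therefore $\int_0^\infty\chi\psi P_t\,(Q(t)-Q(0))\,dt\leq0$. Since $\chi$ is arbitrary, the proposition follows.
\end{proof}

\section{The asymptotic behavior of the monotone quantity}

We use the sharp Folland--Stein inequality on the sphere, which says that constants minimize the Yamabe quotient of the conformal sub-Laplacian. It is due to Jerison and Lee \cite{JL} for $\K=\mathbb C$ (see also \cite{FL}), to Ivanov, Minchev and Vassilev \cite{IMV} for $\K=\mathbb H$, and to Christ, Liu and Zhang \cite{CLZ} for $\K=\mathbb O$.

\begin{lem}\label{FS}
Let $\nabla_\cH$ be the horizontal part of the gradient on the unit sphere. For every smooth function $w$ on $\SS^n$,
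\[
\int_{\SS^n}\Big(|\nabla_\cH w|^2+\frac{q(N-2)}4w^2\Big)\geq\frac{q(N-2)}4\,\omega_n^{\frac2N}\Big(\int_{\SS^n}|w|^{\frac{2N}{N-2}}\Big)^{\frac{N-2}N}.
\]
\end{lem}

The inequality extends to bounded $w$ with $\nabla_\cH w\in L^2$, by convolution over the isotropy group.

We do not know that the $\Sigma_t$ become smooth, so we apply Lemma \ref{FS} through area and volume alone. In the real hyperbolic setting, the link between area minus volume and the Yamabe functional goes back to Seiberg and Witten \cite{SW}. See also \cite{LQS} for the use of the Yamabe inequality at infinity on nonsmooth level sets.

\begin{prop}\label{asym}
Let $r_j\to\infty$, and let $F_j$ be sets of finite perimeter with $B_{r_j-C}\subset F_j\subset B_{r_j+C}$. Then
\[
\liminf_{j\to\infty}\frac{P(F_j)-N|F_j|}{P(F_j)^{\frac{N-2}N}}\geq\frac q{2(N-2)}\,\omega_n^{\frac2N}.
\]
For $F_j=B_{r_j}$ the quotient converges to the right side.
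\end{prop}

\begin{proof}
Put $\rho=e^r/2$ and $\rho_j=e^{r_j}/2$. As $r\to\infty$,
\[
\sinh r\sim\rho,\qquad\lambda\sim\rho^N,\qquad h-N\sim\tfrac q2\rho^{-2}.
\]
Since $\dv\pt_r=h$, we have
\begin{equation}\label{split}
P(F_j)-N|F_j|=\int_{\pt^*F_j}\big(1-\langle\nu,\pt_r\rangle\big)+\int_{F_j}(h-N).
\end{equation}
This gives the statement about balls. In general, we may pass to a subsequence along which the quotient converges to its lower limit, and assume that this limit is finite. Then $P(F_j)$ is comparable to $\rho_j^N$. Both terms on the right of \eqref{split} are nonnegative, so
\[
I_j=\rho_j^{2-N}\int_{\pt^*F_j}\big(1-\langle\nu,\pt_r\rangle\big)
\]
is bounded. Define
\[
w_j(\theta)=\frac{N-2}2\int_0^\infty1_{F_j}(r,\theta)\Big(\frac\rho{\rho_j}\Big)^{\frac{N-2}2}dr .
\]
These functions lie between two positive constants.

Almost every ray from the origin meets $F_j$ in finitely many intervals. If there is more than one, the ray enters $F_j$ at a point of $\pt^*F_j$ where $\langle\nu,\pt_r\rangle<0$. By the area formula, the directions of such rays have measure at most
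\[
\int_{\pt^*F_j}\lambda^{-1}\max(-\langle\nu,\pt_r\rangle,0)\leq C\rho_j^{-2}I_j\to0 .
\]
Integrating along the other rays, we obtain
\begin{align}
\rho_j^{2-N}\int_{F_j}(h-N)&=\frac q{2(N-2)}\int_{\SS^n}w_j^2+o(1),\label{a1}\\
\rho_j^{-N}P(F_j)=\rho_j^{-N}N|F_j|+o(1)&=\int_{\SS^n}w_j^{\frac{2N}{N-2}}+o(1).\label{a2}
\end{align}

To estimate $I_j$, let $\xi$ be a smooth horizontal vector field on $\SS^n$, and let
\[
\Xi=(\rho_j\rho)^{\frac{N-2}2}\lambda^{-1}\xi .
\]
This field is tangent to the spheres $S_r$. Hence
\[
1-\langle\nu,\pt_r\rangle=\tfrac12|\nu-\pt_r|^2\geq\langle\nu,\Xi\rangle-\tfrac12|\Xi|^2 .
\]
The volume element is $\lambda\,dr\,d\theta$, and $\int_{\SS^n}\dv\xi=0$. So the divergence theorem on $F_j\setminus B_1$ gives
\[
\int_{\pt^*F_j}\langle\nu,\Xi\rangle=\frac{2\rho_j^{N-2}}{N-2}\int_{\SS^n}w_j\dv\xi .
\]
On $\pt^*F_j$ we have $|\Xi|^2=(1+o(1))\rho_j^{N-2}\lambda^{-1}|\xi|^2$, where $|\xi|$ is the norm on $\SS^n$. The field $\lambda^{-1}|\xi|^2\pt_r$ is divergence free away from the origin, so
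\[
\int_{\pt^*F_j}\lambda^{-1}|\xi|^2=\int_{\SS^n}|\xi|^2+\int_{\pt^*F_j}\lambda^{-1}|\xi|^2\big(1-\langle\nu,\pt_r\rangle\big).
\]
The last integral is at most $C\rho_j^{-2}\sup|\xi|^2$. Altogether,
\begin{equation}\label{dual}
I_j\geq\frac2{N-2}\int_{\SS^n}w_j\dv\xi-\frac12\int_{\SS^n}|\xi|^2-o(1)\sup|\xi|^2,
\end{equation}
where $o(1)$ does not depend on $\xi$.

Taking $|\xi|\leq1$ in \eqref{dual} shows that the horizontal variations of the $w_j$ are uniformly bounded. Since $\cH$ is bracket generating, such a sequence is precompact in $L^1$ \cite{GN}. So a subsequence converges to a bounded positive function $w$, in every $L^p$ with $p<\infty$. We pass to the limit in \eqref{dual} and take the supremum over $\xi$. This shows that $\nabla_\cH w\in L^2$ and
\[
\liminf I_j\geq\frac2{(N-2)^2}\int_{\SS^n}|\nabla_\cH w|^2 .
\]
With \eqref{split} and \eqref{a1}, we conclude that
\[
\liminf\rho_j^{2-N}\big(P(F_j)-N|F_j|\big)\geq\frac2{(N-2)^2}\int_{\SS^n}\Big(|\nabla_\cH w|^2+\frac{q(N-2)}4w^2\Big).
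\]
The proposition follows from Lemma \ref{FS} and \eqref{a2}.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{main}]
We show that $Q(0)\geq0$. Suppose that $Q(0)=-2\delta<0$. By Proposition \ref{mono} and H\"older's inequality, for almost every $t$,
\[
\int_{\Sigma_t}\frac1{|\bn u|}\geq P_t^{\frac32}\Big(\int_{\Sigma_t}|\bn u|^2\Big)^{-\frac12}\geq\frac{P_t}{\sqrt{h^2-2\delta\psi}}\geq\frac{P_t}h+\frac{\delta\psi P_t}{h^3}.
\]
Here $P_t/h=\frac d{dt}|B_{r(t)}|$, and $\psi P_t/h^3$ is asymptotic to a positive multiple of $P_t^{(N-2)/N}$. By the coarea formula there is $\delta'>0$ such that
\[
|E_t|\geq|B_{r(t)}|+\delta'P_t^{\frac{N-2}N}\qquad\text{for large }t .
\]
On the other hand, $P(E_t)=|S_{r(t)}|$, and Theorem \ref{HI}(ii) gives $B_{r(t)-C}\subset E_t\subset B_{r(t)+C}$ for large $t$. This contradicts Proposition \ref{asym}.

Thus $\int_\Sigma H_+^2\geq\cW(P_0)$. Since $E_t\supset\Omega$ for all $t>0$, we have $P_0\geq P^*(\Omega)$. By \eqref{Wprime},
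\begin{equation}\label{plus}
\int_\Sigma H_+^2\geq\cW(P^*(\Omega)),
\end{equation}
which implies \eqref{maineq}.
\end{proof}

\section{The equality case and the isoperimetric inequality}

We begin with two remarks. First, the divergence theorem for $\pt_r$ gives
\begin{equation}\label{cut}
P(F)\geq P(F\cap B_R)+N|F\setminus B_R|
\end{equation}
for sets $F$ of finite volume and perimeter. So the minimization problems below have solutions inside a fixed ball.

Second, a connected hypersurface with $A=a(r)\id_\cV\oplus\, b(r)\id_\cH$ lies in a geodesic sphere of radius $r$. Indeed, the inward normal Jacobi fields are parallel fields multiplied by $\cosh2t-\frac a2\sinh2t$ or $\cosh t-b\sinh t$. These vanish at $t=r$, so the map $x\mapsto\exp_x(-r\nu)$ is constant.

Minimizers may be singular when $n\geq7$, so we need an extension of \eqref{plus}.

\begin{lem}\label{sing}
Let $F$ be a nonempty bounded open set, and let $\mathcal S\subset\pt F$ be a compact set whose $(n-2)$-dimensional Hausdorff measure is zero. Suppose that $F$ is a $C^{1,1}$ domain near each point of $\pt F\setminus\mathcal S$, and that $\pt F\setminus\mathcal S$ is smooth in a neighbourhood of $\mathcal S$. Then
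\[
\int_{\pt F\setminus\mathcal S}H_+^2\geq\cW(P^*(F)).
\]
\end{lem}

\begin{proof}
Suppose that the boundaries of two domains meet transversally and are smooth near their intersection. We claim that the corner of the union can be rounded outwards with an arbitrarily small increase of $\int H_+^2$. Let $f_1,f_2$ be the signed distance functions, negative inside. Near the corner, replace $\min(f_1,f_2)$ by
\[
f=\tfrac12\big(f_1+f_2-g_\delta(f_1-f_2)\big),
\]
where $g_\delta$ is smooth and convex, and $g_\delta(x)=|x|$ for $|x|\geq\delta$. Then $f\leq\min(f_1,f_2)$ and $\bn^2f\leq C\bar g$. Also $\bn f$ is a convex combination of $\bn f_1$ and $\bn f_2$, so $|\bn f|\geq1/C$ by transversality. The new part of the boundary therefore has $H\leq C$, and its area is $O(\delta)$. This proves the claim.

Cover $\mathcal S$ by finitely many balls with $\sum r_j^{n-2}$ small. Their boundaries have $\int H^2\leq Cr_j^{n-2}$. We unite these balls one at a time and then unite the result with $F$, rounding the corners at each step. By Sard's theorem, slight enlargements make all the intersections transversal. We obtain a $C^{1,1}$ domain, which we approximate from outside by smooth domains in $C^1\cap W^{2,2}$.

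This gives smooth domains $\Omega\supset F$ for which $\int_{\pt\Omega}H_+^2$ exceeds $\int_{\pt F\setminus\mathcal S}H_+^2$ by as little as we like. Since $P^*(\Omega)\geq P^*(F)$, the lemma follows from \eqref{plus} and \eqref{Wprime}.
\end{proof}

\begin{proof}[Proof of the equality case in Theorem \ref{main}]
Balls are outward minimizing, so they give equality. Conversely, suppose that equality holds in \eqref{maineq}. Then $H\geq0$ by \eqref{plus}. For $0<\ep<1$ let $V$ be a compactly supported vector field that equals $\nu/(H+\ep)$ on $\Sigma$. Let $\Omega_\delta\supset\Omega$ be the image of $\Omega$ under its flow at a small time $\delta>0$. The first variation of $\int H^2$ is
\[
J_\ep=\int_\Sigma\frac H{H+\ep}\big(H^2-2|A|^2-2\Ric(\nu,\nu)\big)-2\int_\Sigma\frac{|\nabla H|^2}{(H+\ep)^2}.
\]
Applying \eqref{maineq} to $\Omega_\delta$ and using \eqref{Wprime}, we get
\begin{equation}\label{first}
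J_\ep\geq(h^2-2\psi)\liminf_{\delta\to0^+}\frac{P^*(\Omega_\delta)-P^*(\Omega)}\delta\geq0 .
\end{equation}
So $\nabla\log(H+\ep)$ is bounded in $L^2$ as $\ep\to0$. No component of $\Sigma$ is minimal, as one sees at a point farthest from the origin. The Poincar\'e inequality then shows that $H>0$ almost everywhere.

Let $F\supset\Omega$ attain $P^*(\Omega)$. By the regularity theory of the obstacle problem (\cite[Theorem 1.3]{HI}, \cite{FM}), $\pt F$ is $C^{1,1}$ near $\Sigma$, with mean curvature $H$ almost everywhere on $\pt F\cap\Sigma$. Away from $\Sigma$ it is a smooth minimal hypersurface, outside a compact set of dimension at most $n-7$. Lemma \ref{sing} gives $\int_{\pt F\cap\Sigma}H^2\geq\int_\Sigma H^2$, and hence $\Sigma\subset\pt F$. As $P(F)\leq|\Sigma|$, it follows that $F=\Omega$. In particular $|\Sigma|=|S_r|$.

Now let $F_\delta$ attain $P^*(\Omega_\delta)$. By the uniqueness just proved, $F_\delta\to\Omega$ in $L^1$ and $P(F_\delta)\to|\Sigma|$. Flowing $F_\delta$ back for time $\delta$ gives a set that contains $\Omega$. By Reshetnyak's continuity theorem,
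\[
P(F_\delta)\geq|\Sigma|+\delta\int_{\pt^*F_\delta}\dv^\top V-C\delta^2=|\Sigma|+\delta\int_\Sigma\frac H{H+\ep}+o(\delta),
\]
where $\dv^\top$ is the tangential divergence. We insert this in \eqref{first}, let $\ep\to0$, and use $\int_\Sigma H^2=h^2|\Sigma|$. The result is
\[
\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)+\int_\Sigma\frac{|\nabla H|^2}{(H+1)^2}\leq\psi|\Sigma| .
\]
Comparing with the integral of \eqref{keyeq}, we see that $H$ is locally constant and that $A=\frac Hh(a\id_\cV\oplus\, b\id_\cH)$. Then $\dv Y=kq(H^2/h^2-1)$, and integration over each component gives $H=h$. So each component is a geodesic sphere of radius $r$. There is only one, because $|\Sigma|=|S_r|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Define $\Phi$ by $\Phi(|B_r|)=|S_r|$ and $\Phi(0)=0$. Then $\Phi'=h$ and $\Phi''=-\psi/|S_r|$ at $|B_r|$. Suppose that $P(F_0)<\Phi(|F_0|)$ for some $F_0$. By \eqref{cut} we may assume that $F_0$ is bounded. Choose $\vartheta\in C_c^\infty(M)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $F_0$. By \eqref{cut} and compactness, the functional
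\[
F\mapsto P(F)-\Phi\Big(\int_F\vartheta\Big)
\]
has a minimizer $F$ among bounded sets, and the minimum is negative. Define $r$ and $r'$ by $\int_F\vartheta=|B_r|$ and $P(F)=|S_{r'}|$. Then $0<r'<r$.

Since $\Phi$ is increasing, $F$ is outward minimizing. It is also an almost minimizer of perimeter. Hence its boundary is smooth outside a compact set of dimension at most $n-7$ \cite{Ma,Mo1}, and there $H=h(r)\vartheta$. Lemma \ref{sing} gives
\[
h(r')^2P(F)\leq\int_{\pt^*F}H^2\leq h(r)^2P(F).
\]
This is impossible, because $h$ is strictly decreasing. The inequality is proved.

Suppose now that $|F|=|B_r|$ and $P(F)=|S_r|$. Then $F$ is an isoperimetric region in a homogeneous space. So it is bounded \cite[Chapter 13]{Mo2}, and its boundary consists of a smooth part $\Sigma$ and a compact set $\mathcal S$ of dimension at most $n-7$ \cite{Mo1}. Since $F$ minimizes $P-\Phi(|\cdot|)$, the first and second variations give $H=h(r)$ and
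\[
\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)f^2\leq\int_\Sigma|\nabla f|^2+\frac\psi{|\Sigma|}\Big(\int_\Sigma f\Big)^2
\]
for Lipschitz $f$ with compact support in $\Sigma$. Covering $\mathcal S$ by balls with $\sum r_j^{n-2}$ small, and using the area bound $Cr_j^n$ in each, we find such functions $0\leq f_l\leq1$ with $f_l\to1$ and $\int|\nabla f_l|^2\to0$. It follows that $A\in L^2$ and
\[
\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)\leq\psi|\Sigma| .
\]
By Lemma \ref{ident}, $\dv Y\in L^1$ and $\int_\Sigma\dv Y=-\lim\int_\Sigma\langle Y,\nabla f_l\rangle=0$. So equality holds in \eqref{keyeq} everywhere on $\Sigma$, and $A=a\id_\cV\oplus\, b\id_\cH$.

A component of $\Sigma$ is therefore an open subset of a geodesic sphere $S$ of radius $r$. It is also closed in the connected set $S\setminus\mathcal S$, so it equals this set. Its area is already $P(F)$, and hence $F$ is the ball bounded by $S$.
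\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, {\it Sharp geometric inequalities for closed hypersurfaces in manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{222} (2020), 1033--1101.

\bibitem{Be} W. Beckner, {\it Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{BPP} L. Benatti, A. Pluda and M. Pozzetta, {\it Fine properties of nonlinear potentials and a unified perspective on monotonicity formulas}, arXiv:2411.06462.

\bibitem{BHW} S. Brendle, P.-K. Hung and M.-T. Wang, {\it A Minkowski inequality for hypersurfaces in the anti-de Sitter--Schwarzschild manifold}, Comm. Pure Appl. Math. \textbf{69} (2016), 124--144.

\bibitem{CLZ} M. Christ, H. Liu and A. Zhang, {\it Sharp Hardy--Littlewood--Sobolev inequalities on the octonionic Heisenberg group}, Calc. Var. Partial Differential Equations \textbf{55} (2016), Art. 11.

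\bibitem{LG} L. L. de Lima and F. Gir\~ao, {\it An Alexandrov--Fenchel-type inequality in hyperbolic space with an application to a Penrose inequality}, Ann. Henri Poincar\'e \textbf{17} (2016), 979--1002.

\bibitem{FM} M. Fogagnolo and L. Mazzieri, {\it Minimising hulls, $p$-capacity and isoperimetric inequality on complete Riemannian manifolds}, J. Funct. Anal. \textbf{283} (2022), 109638.

\bibitem{FL} R. L. Frank and E. H. Lieb, {\it Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. \textbf{176} (2012), 349--381.

\bibitem{GN} N. Garofalo and D.-M. Nhieu, {\it Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. \textbf{49} (1996), 1081--1144.

\bibitem{GWZ} H. Gluck, F. Warner and W. Ziller, {\it The geometry of the Hopf fibrations}, Enseign. Math. \textbf{32} (1986), 173--198.

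\bibitem{Gr} M. Gromov, {\it Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, Boston, 1999.

\bibitem{GL} P. Guan and J. Li, {\it The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.

\bibitem{Hu} Y. Hu, {\it Willmore inequality on hypersurfaces in hyperbolic space}, Proc. Amer. Math. Soc. \textbf{146} (2018), 2679--2688.

\bibitem{HI} G. Huisken and T. Ilmanen, {\it The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{IMV} S. Ivanov, I. Minchev and D. Vassilev, {\it The optimal constant in the $L^2$ Folland--Stein inequality on the quaternionic Heisenberg group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{11} (2012), 635--652.

\bibitem{JL} D. Jerison and J. M. Lee, {\it Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. \textbf{1} (1988), 1--13.

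\bibitem{JY} X. Jin and J. Yin, {\it Willmore-type inequality for closed hypersurfaces in complete manifolds with Ricci curvature bounded below}, arXiv:2402.02465.

\bibitem{Kl} B. Kleiner, {\it An isoperimetric comparison theorem}, Invent. Math. \textbf{108} (1992), 37--47.

\bibitem{LQS} G. Li, J. Qing and Y. Shi, {\it Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, arXiv:1410.6402.

\bibitem{LWX} H. Li, Y. Wei and C. Xiong, {\it A geometric inequality on hypersurface in hyperbolic space}, Adv. Math. \textbf{253} (2014), 152--162.

\bibitem{Ma} F. Maggi, {\it Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem{Mo1} F. Morgan, {\it Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.

\bibitem{Mo2} F. Morgan, {\it Geometric measure theory: a beginner's guide}, 4th ed., Academic Press, 2009.

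\bibitem{P1} G. Pipoli, {\it Inverse mean curvature flow in complex hyperbolic space}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 1107--1135.

\bibitem{P2} G. Pipoli, {\it Inverse mean curvature flow in quaternionic hyperbolic space}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. \textbf{29} (2018), 153--171.

\bibitem{Ros} A. Ros, {\it The isoperimetric problem}, in Global theory of minimal surfaces, Clay Math. Proc. \textbf{2}, Amer. Math. Soc., 2005, 175--209.

\bibitem{SW} N. Seiberg and E. Witten, {\it The D1/D5 system and singular CFT}, J. High Energy Phys. (1999), no. 4, 017.

\bibitem{S1} L. Silini, {\it Approaching the isoperimetric problem in $H^m_{\mathbb C}$ via the hyperbolic log-convex density conjecture}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem{S2} L. Silini, {\it Quantitative $C^1$-stability of spheres in rank one symmetric spaces of non-compact type}, preprint, 2023.

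\bibitem{Ya} K. Yano, {\it On harmonic and Killing vector fields}, Ann. of Math. \textbf{55} (1952), 38--45.

\end{thebibliography}

\end{document}
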